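\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S}
\newcommand{\K}{\mathcal K}
\newcommand{\E}{\mathcal E}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Least energy nodal solutions]{Least energy nodal solutions for the fractional Yamabe problem on Heisenberg groups and Euclidean spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in all sufficiently large dimensions, the Yamabe equation on $\R^n$ and the CR Yamabe equation on the Heisenberg group $\mathbb H^n$ have a solution of least energy among \emph{all} nodal (sign-changing) solutions. Its energy lies strictly between two and seven times the energy of the standard bubble. The same holds for the conformally invariant equations of every order $2\gamma$ with $0<\gamma\le\theta Q$, where $Q$ is the homogeneous dimension and $\theta<1/2$ is fixed. The proof combines a blow-up analysis which needs no classification of positive solutions, a rigidity property of packings of six horoballs, and a hexagonal test configuration.
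\end{abstract}

\maketitle

\section{Introduction}

Since the work of Ding \cite{Ding} it has been known that the Yamabe equation has infinitely many sign-changing solutions of finite energy. Many more have been constructed since, by symmetry reduction or by gluing; see e.g.\ \cite{BSW,CPW,dPMPP}. Much less is known about the set of all such solutions. A first question is whether it has a lowest element, that is, whether the equation has a first excited state.

We study this question for the \emph{fractional Yamabe problem} on the Heisenberg group,
\[
\mathcal L_\gamma u=|u|^{\frac{4\gamma}{Q-2\gamma}}u\ \text{ on }\mathbb H^n,\qquad u\in D^\gamma(\mathbb H^n),\qquad Q=2n+2,
\eqno{(\mathbf{FYH})_\gamma}
\]
and for its Euclidean counterpart,
\[
(-\Delta)^\gamma u=|u|^{\frac{4\gamma}{Q-2\gamma}}u\ \text{ on }\R^n,\qquad u\in \dot H^\gamma(\R^n),\qquad Q=n.
\eqno{(\mathbf{FYE})_\gamma}
\]
Here $0<\gamma<Q/2$, $\mathcal L_\gamma$ is the CR fractional sub-Laplacian and $D^\gamma(\mathbb H^n)$ is its energy space; see \cite{BFM,FGMT}. All functions are real-valued.

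The extremals of the sharp Sobolev inequalities \cite{JL,Lieb,FL} are positive solutions, called the standard bubbles. The energy of a weak solution is $\frac\gamma Q\int|u|^{2Q/(Q-2\gamma)}$. We write $\E(u)$ for this energy divided by that of a standard bubble, and we put
\[
\E_*=\inf\{\E(u):\ u\text{ is a sign-changing weak solution}\}.
\]
No symmetry is imposed in this infimum. Our main result is the following.

\begin{theorem}\label{main}
The following statements hold for each of the problems $(\mathbf{FYH})_\gamma$ and $(\mathbf{FYE})_\gamma$.
\begin{enumerate}
\item[\rm(i)] For every $n\ge1$ and $0<\gamma<Q/2$ one has $\E_*>2$.
\item[\rm(ii)] For every $\theta\in(0,\frac12)$ there is $n_\theta$ such that, if $n\ge n_\theta$ and $0<\gamma\le\theta Q$, then $\E_*$ is attained and
\[
2<\E_*<7 .
\]
Moreover, if $M<\min\{7,\E_*+1\}$, the sign-changing solutions with $\E(u)\le M$ form a compact subset of the energy space modulo the conformal group.
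\end{enumerate}
In particular, in all but finitely many dimensions, the Yamabe equation and the CR Yamabe equation $(\gamma=1)$ have a least energy nodal solution.
\end{theorem}

We first recall what was known. For $(\mathbf{FYE})_1$, Weth \cite{Weth} proved that $\E_*>2$. Clapp, Pistoia and Weth \cite{CPW} proved that $\E_*<10$ for $n\ge7$, with larger bounds for $3\le n\le 6$. The lowest nodal energy level on other manifolds was studied by Premoselli and V\'etois \cite{PV}. On $\mathbb H^n$, nodal solutions were found by Maalaoui and Martino \cite{MM} for $\gamma=1$, and by Krist\'aly \cite{K} and Guidi, Maalaoui and Martino \cite{GMM} for fractional orders. We know of no published result asserting that $\E_*$ is attained, for either problem.

The difficulty is that nodal solutions do not minimize any known variational problem on the whole energy space, so a minimizing sequence cannot be compared with test functions. It might split into positive and negative bubbles whose attractions and repulsions cancel. Such configurations are the subject of a conjecture of Bahri and Xu \cite{BX} on the Newtonian kernel in $\R^3$, which Chen, Ge, Jia and Lu \cite{CGJL} verified for at most five points and for collinear points. For general kernels, cancelling configurations do exist (Remark \ref{pent}).

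Our strategy has three steps. First, we show that if exact solutions split into $k\ge 2$ profiles of constant sign, then there is a \emph{balanced configuration} of at most $k$ point charges (Proposition \ref{blow}). We work with the integral equation, in the conformal frame centered midway between the two closest profiles. The necks are controlled by Lorentz space duality, an idea used by Laurain and Rivi\`ere \cite{LR} for elliptic systems in dimension two. Second, we prove that a balanced configuration has at least seven points when $Q-2\gamma$ is large (Proposition \ref{six}). Third, we construct a nodal solution with $\E<7$ (Proposition \ref{hex}), starting from a positive bubble surrounded by six negative ones. This is a crown as in \cite{dPMPP}, but of borderline size. For a polygon around a central bump, attraction dominates from seven vertices on (compare \cite{MPW}); for the hexagon the leading interactions cancel. An inequality of Clarkson type shows that the next term has the favourable sign.

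\medskip
\emph{Plan of the paper.} Section \ref{s2} contains the common formulation of the two problems on a sphere and the tools we need. Section \ref{s3} is devoted to the proof of Theorem \ref{main}: the three steps above are carried out in \S\ref{s31}, \S\ref{s32} and \S\ref{s33}, and they are combined in \S\ref{s34}.

\section{Preliminaries}\label{s2}

\subsection{The integral equation on the sphere}
Let $\mathbb K=\C$ for $(\mathbf{FYH})_\gamma$ and $\mathbb K=\R$ for $(\mathbf{FYE})_\gamma$. Let $\Sp$ be the unit sphere of $\mathbb K^{n+1}$, with its invariant probability measure $\sigma$. Put
\[
a=\frac{Q-2\gamma}2,\qquad p=\frac Qa>2,\qquad p'=\frac p{p-1},\qquad \rho(\zeta,\eta)=|1-\zeta\cdot\bar\eta|,\qquad N(u)=|u|^{p-2}u .
\]
Define
\[
\K f(\zeta)=\kappa\int_\Sp\rho(\zeta,\eta)^{-a}f(\eta)\,d\sigma(\eta),
\]
where $\kappa>0$ is chosen so that $\K1=1$. The operator $\K$ is a positive multiple of the inverse of the intertwining operator of order $2\gamma$. It is positive definite, and it is compact on $L^r(\Sp)$ for $1\le r<\infty$. The sharp Hardy--Littlewood--Sobolev inequality \cite{Lieb,FL} reads
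\begin{equation}\label{HLS}
\|\K f\|_p\le\|f\|_{p'} .
\end{equation}
After the Cayley transform (see \cite[\S3.1]{K}) or the stereographic projection, and multiplication by a constant, weak solutions of our problems become the solutions of
\begin{equation}\label{eq}
u=\K N(u),\qquad u\in L^p(\Sp).
\end{equation}
The constant $1$ is a standard bubble. Thus $\E(u)=\int|u|^p\,d\sigma$, and we use this notation for all $u\in L^p$. For solutions, convergence in $L^p$ is equivalent to convergence in the energy space.

By \eqref{HLS}, a nonzero solution has $\E(u)\ge1$. Write $u=u^+-u^-$ and $f=N(u)$, and let
\[
\mathcal N=\Big\{u\in L^p:\ u^\pm\neq0,\ \int f^\pm(u-\K f)\,d\sigma=0\Big\}.
\]
This set contains all nodal solutions. For $u\in\mathcal N$ we have
\[
\E(u^\pm)=\int f^\pm\K f^\pm-\int f^+\K f^-<\E(u^\pm)^{2/p'},
\]
and therefore
\begin{equation}\label{double}
\E(u^+)>1,\qquad \E(u^-)>1\qquad(u\in\mathcal N).
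\end{equation}

Since $\rho\ge\frac12|\zeta-\eta|^2$, inequality \eqref{HLS} has a local form. If $E\subset F$ and $\operatorname{dist}(E,\Sp\setminus F)\ge\delta$, then
\begin{equation}\label{loc}
\|\K f\|_{L^p(E)}\le\|f\|_{L^{p'}(F)}+C\delta^{-2a}\|f\|_1 .
\end{equation}

\subsection{The conformal group}
On $\mathbb K^{n+1}\times\mathbb K$ consider the form $[(y,s),(y',s')]=s\bar s'-y\cdot\bar y'$. Its isometry group $\mathbf G$ acts on the closed unit ball, a point $b$ being identified with the line through $(b,1)$. The action on the open ball is transitive, has compact stabilizers, and preserves the hyperbolic distance $d$ given by
\[
\cosh d(b,b')=\frac{|1-b\cdot\bar b'|}{\sqrt{(1-|b|^2)(1-|b'|^2)}} .
\]
The action on $\Sp$ includes the translations and dilations of $\mathbb H^n$ or $\R^n$. For $|b|<1$ and $g\in\mathbf G$ set
\[
U_b(\zeta)=\frac{(1-|b|^2)^{a/2}}{|1-\zeta\cdot\bar b|^{a}},\qquad T_gu=U_{g(0)}\,(u\circ g^{-1}).
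\]
The Jacobian $J_g$ of $g$ on $\Sp$ satisfies $J_{g^{-1}}=U_{g(0)}^p$ and
\begin{equation}\label{inv}
J_g(\zeta)^{1/p}J_g(\eta)^{1/p}\rho(g\zeta,g\eta)^{-a}=\rho(\zeta,\eta)^{-a}.
\end{equation}
Hence the $T_g$ are isometries of $L^p$ which commute with $u\mapsto \K N(u)$. In particular $\K(U_b^{p-1})=U_b$.

If $g_j(0)\to x\in\Sp$ and $g_j^{-1}(0)\to\xi$, then $g_j\to x$ locally uniformly on $\Sp\setminus\{\xi\}$. In that case, for every $W\in L^p$,
\begin{equation}\label{conc}
T_{g_j}W\rightharpoonup0,\qquad |T_{g_j}W|^p\,d\sigma\rightharpoonup\E(W)\delta_x .
\end{equation}

\subsection{Lorentz spaces}
The kernel $\rho(\cdot,\eta)^{-a}$ is bounded in $L^{p/2,\infty}$ uniformly in $\eta$. So $\K$ maps $L^1$ to $L^{p/2,\infty}$ and $L^{p/(p-2),1}$ to $L^\infty$. By real interpolation \cite[\S5.3]{BL}, it maps $L^{p',r}$ to $L^{p,r}$ for every $r>0$. A solution of \eqref{eq} therefore satisfies
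\[
\|u\|_{p,r}\le C\|u\|_{p,(p-1)r}^{p-1}.
\]
Iterating from $L^{p,p}=L^p$, we see that solutions of bounded energy are bounded in $L^{p,r}$ for every $r>0$.

\begin{lemma}\label{neck}
For every $M>0$ there are $C,\beta>0$ such that, for every solution $u$ with $\E(u)\le M$ and every measurable $E\subset\Sp$,
\[
\|N(u)\|_{L^1(E)}\le C\|u\|_{L^p(E)}^\beta\|N(u)\|_1 .
\]
\end{lemma}

\begin{proof}
H\"older's inequality in Lorentz spaces gives
\[
\int_E|u|^{p-1}\le C\|u1_E\|_{p,p-2}^{p-2}\|u\|_{p/2,\infty}\le C\|u1_E\|_{p,p-2}^{p-2}\|N(u)\|_1 .
\]
It remains to interpolate $L^{p,p-2}$ between $L^{p,p}$ and $L^{p,r}$ with $r<p-2$.
\end{proof}

\subsection{Profile decomposition}
A bounded sequence $(u_j)$ in $L^p$ is an \emph{approximate solution} if $u_j-\K N(u_j)\to0$ in $L^p$. The next lemma is a version of the global compactness theorem of Struwe \cite{St}; for the CR case see \cite{GMM}. We include a proof covering all our cases.

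\begin{lemma}\label{prof}
Let $(u_j)$ be an approximate solution. The following hold along a subsequence.
\begin{enumerate}
\item[\rm(a)] $u_j$ converges to a solution $W$, weakly in $L^p$ and strongly in $L^r$ for $r<p$. Moreover $\E(u_j)=\E(W)+\E(u_j-W)+o(1)$, and $|u_j-W|^pd\sigma$ converges weakly to a finite sum of atoms, each of mass at least $1$.
\item[\rm(b)] There are $k\ge0$ nonzero solutions $W_1,\dots,W_k$, called profiles, and elements $g_{ij}\in\mathbf G$ such that $d(g_{ij}(0),g_{lj}(0))\to\infty$ for $i\ne l$ and
\[
T_{g_{ij}}^{-1}u_j\rightharpoonup W_i,\qquad \Big\|u_j-\sum_iT_{g_{ij}}W_i\Big\|_p\to0,\qquad \E(u_j)\to\sum_i\E(W_i).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Compactness of $\K$ gives convergence almost everywhere and in $L^r$, $r<p$, to a solution $W$. The Brezis--Lieb argument gives the splitting of $\E$ and shows that $N(u_j)-N(W)-N(u_j-W)\to0$ in $L^{p'}$. So $v_j=u_j-W$ is an approximate solution, and $\|N(v_j)\|_1\to0$. Let $\nu$ be the limit of $|v_j|^pd\sigma$. Applying \eqref{loc} to small neighborhoods of a compact set $E$, we get $\nu(E)\le\nu(E)^{p-1}$. Thus $\nu(E)=0$ or $\nu(E)\ge1$, which proves (a).

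(b) Suppose $\E(u_j)\to m>0$, and view $|u_j|^pd\sigma$ as a measure on $\mathbb H^n$ or $\R^n$. After a translation and a dilation, the largest mass of a unit ball equals $\frac12\min\{m,1\}$ and is attained at the origin. Any limit measure then charges the closed unit ball and has no atom of mass at least $1$ there. By (a), the transformed sequence has a nonzero weak limit $W_1$.

Subtract $T_{g_{1j}}W_1$ and repeat. Each remainder is an approximate solution which tends weakly to zero in all the frames already used. Hence each new frame diverges from the earlier ones, and by \eqref{conc} this property of the remainder persists. Each step lowers the limiting energy by at least $1$, so the process stops.
\end{proof}

\section{Proof of Main Theorem}\label{s3}

\subsection{Blow-up and balanced configurations}\label{s31}
A \emph{balanced configuration} with exponent $a$ consists of $k\ge2$ distinct points $x_i\in\Sp$ and nonzero real numbers $c_i$ such that, for every $i$, the function
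\[
H_i(\zeta)=\sum_{l\ne i}c_l\,\rho(\zeta,x_l)^{-a},\qquad\zeta\in\Sp,
\]
vanishes at $x_i$ together with its differential. Clearly $k=2$ is impossible.

\begin{proposition}\label{blow}
Let $0<\gamma<Q/2$. Suppose that a bounded sequence of solutions of \eqref{eq} has $k\ge2$ profiles, none of which changes sign. Then there is a balanced configuration with exponent $a$ and at most $k$ points.
\end{proposition}

We need an identity of Pohozaev type. Call a smooth vector field $Z$ on $\Sp$ \emph{admissible} if $\mathbb K=\R$, or if $\mathbb K=\C$ and $Z$ is a contact field. Letting $Z$ act on both variables of $\rho$, put
\[
B_Z(\zeta,\eta)=Z(\rho^{-a})+\frac{\dv Z(\zeta)+\dv Z(\eta)}p\,\rho^{-a}.
\]
By \eqref{inv}, $B_Z$ vanishes on $O\times O$ whenever $Z$ agrees on the open set $O$ with a field generated by $\mathbf G$.

\begin{lemma}\label{poh}
If $Z$ is admissible, then $|B_Z|\le C\rho^{-a}$. For every solution $u$, with $f=N(u)$,
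\[
\iint B_Z(\zeta,\eta)f(\zeta)f(\eta)\,d\sigma(\zeta)\,d\sigma(\eta)=0 .
\]
\end{lemma}

\begin{proof}
Let $\Phi_t$ be the flow of $Z$ and $h=1-\zeta\cdot\bar\eta$. As a function of $\eta$, $h$ vanishes at $\eta=\zeta$, and its differential there vanishes on the horizontal space $\{v:\zeta\cdot\bar v=0\}$. Since $\Phi_t$ preserves horizontal spaces, the same is true of $h(\Phi_t\zeta,\Phi_t\eta)$, and hence of $Zh$. Taylor's formula gives $|Zh|\le C(|h|+|\zeta-\eta|^2)\le C\rho$. This proves the bound.

Next we show that $u\in W^{1,p}(\Sp)$. Let $r_t$ be a one-parameter group of isometries of $\mathbb K^{n+1}$. The quotient $v_t=(u\circ r_t-u)/t$ satisfies $v_t=\K(V_tv_t)$, where $V_t\to V=(p-1)|u|^{p-2}$ in $L^{p/(p-2)}$. The operator $v\mapsto\K(Vv)$ is compact on $L^p$, as one sees by approximating $V$ by bounded functions. If $\|v_t\|_p\to\infty$ along a sequence $t\to0$, then $v_t/\|v_t\|_p$ has a strongly convergent subsequence. Its limit is nonzero, but it also tends to zero in distributions, a contradiction. The generators of the groups $r_t$ span every tangent space. So $u\in W^{1,p}$ and $f\in W^{1,p'}$.

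Consequently $f_t=J_{\Phi_{-t}}^{1/p'}\,f\circ\Phi_{-t}$ is differentiable at $t=0$ in $L^{p'}$. Its norm is constant and $\K f=|f|^{p'-2}f$, so the derivative of $\int f_t\K f_t$ at $t=0$ vanishes. On the other hand,
\[
\int f_t\K f_t=\kappa\iint J_{\Phi_t}(\zeta)^{1/p}J_{\Phi_t}(\eta)^{1/p}\rho(\Phi_t\zeta,\Phi_t\eta)^{-a}f(\zeta)f(\eta).
\]
The bound just proved and \eqref{HLS} allow us to differentiate under the integral sign.
\end{proof}

\begin{proof}[Proof of Proposition \ref{blow}]
We pass to subsequences freely. Put $f_j=N(u_j)$ and $b_{ij}=g_{ij}(0)$.

\emph{Step 1: the frame.} We may assume that $d_j=d(b_{1j},b_{2j})$ is the smallest of the mutual distances. After applying elements of $\mathbf G$, we may also assume that $0$ is the midpoint of $b_{1j}$ and $b_{2j}$. By the triangle inequality, $d(0,b_{ij})\ge d_j/2$ for all $i$. Set
\[
q_{ij}=(1-|b_{ij}|^2)^{a/2},\qquad q_j=q_{1j}=q_{2j}=\cosh^{-a}(d_j/2)\to0 .
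\]
We may assume that $b_{ij}\to x_i\in\Sp$, $g_{ij}^{-1}(0)\to\xi_i\in\Sp$ and $q_{ij}/q_j\to\lambda_i\in[0,1]$. The set $I=\{i:\lambda_i>0\}$ contains $1$ and $2$. For $i\ne l$ we have $\cosh d(b_{ij},b_{lj})\ge\cosh^2(d_j/2)$, that is,
\[
|1-b_{ij}\cdot\bar b_{lj}|\ge(q_{ij}q_{lj}/q_j^2)^{1/a}.
\]
Hence the points $x_i$, $i\in I$, are distinct.

\emph{Step 2: the charges.} For small $\delta>0$ let $S_i=\Sp\setminus B(\xi_i,\delta)$ and $C_{ij}=g_{ij}(S_i)$, and let $E_j=\Sp\setminus\bigcup_iC_{ij}$. The set $C_{ij}$ shrinks to $x_i$ as $j\to\infty$. By Lemma \ref{prof}(a), $N(T_{g_{ij}}^{-1}u_j)\to N(W_i)$ in $L^1$. Changing variables, we find
\[
\frac1{q_{ij}}\int_{C_{ij}}f_j=\frac1{q_{ij}}\int_{S_i}N(T_{g_{ij}}^{-1}u_j)\,U_{g_{ij}^{-1}(0)}\ \longrightarrow\ m_i(\delta):=\int_{S_i}N(W_i)\,\rho(\cdot,\xi_i)^{-a}.
\]
Since $W_i$ has one sign, we also have $q_{ij}^{-1}\int_{C_{ij}}|f_j|\to|m_i(\delta)|$, and $|m_i(\delta)|$ increases as $\delta\downarrow0$. Furthermore
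\[
\limsup_j\|u_j\|_{L^p(E_j)}\le\sum_i\|W_i\|_{L^p(B(\xi_i,\delta))}.
\]
By Lemma \ref{neck}, $\|f_j\|_{L^1(E_j)}\le\varepsilon(\delta)\|f_j\|_1$ for large $j$, where $\varepsilon(\delta)\to0$ as $\delta\to0$.

Fixing one $\delta$ with $\varepsilon(\delta)\le\frac12$, we get $\|f_j\|_1\le Cq_j$. It follows that $c_i=\lambda_i\lim_{\delta\to0}m_i(\delta)$ is finite and nonzero for $i\in I$. Letting first $j\to\infty$ and then $\delta\to0$, we obtain
\begin{equation}\label{charges}
q_j^{-1}f_j\,d\sigma\rightharpoonup\sum_{i\in I}c_i\delta_{x_i}.
\end{equation}

\emph{Step 3: away from the charges.} Let $\Sigma=\{x_1,\dots,x_k\}$, $F_s=\{\operatorname{dist}(\cdot,\Sigma)\ge s\}$ and $A_j(s)=\|u_j\|_{L^p(F_s)}$. By \eqref{conc}, $A_j(s)\to0$ for each $s>0$. By \eqref{loc},
\[
A_j(s')\le A_j(s'')^{p-1}+C(s'-s'')^{-2a}q_j\qquad(0<s''<s').
\]
For large $j$ we have $A_j(s/2)^{p-2}\le2^{-2a-1}$. Iterating along the radii $\frac s2(1+2^{-m})$, $m\ge0$, and summing a geometric series, we obtain $A_j(s)\le C_sq_j$.

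\emph{Step 4: balancing.} Fix $i\in I$ and a vector field $X$ generated by $\mathbf G$. Multiply $X$ (if $\mathbb K=\R$) or its contact Hamiltonian (if $\mathbb K=\C$) by a cut-off function. For small $s$ this gives an admissible $Z$ which equals $X$ on $B(x_i,3s)$ and vanishes on $B(x,3s)$ for the other points $x\in\Sigma$.

Let $0\le\chi\le1$ be continuous, equal to $1$ on $F_{2s}$ and to $0$ outside $F_s$. By \eqref{HLS} and Step 3,
\[
\iint|B_Z|\,|\chi f_j|(\zeta)\,|\chi f_j|(\eta)\le CA_j(s)^{2(p-1)}=o(q_j^2).
\]
The kernel $(1-\chi(\zeta)\chi(\eta))B_Z(\zeta,\eta)$ vanishes near the diagonal, so it is continuous on $\Sp\times\Sp$. Dividing the identity of Lemma \ref{poh} by $q_j^2$ and using \eqref{charges}, we get
\[
2c_i\Big(XH_i+\frac1p(\dv X)H_i\Big)(x_i)=0,\qquad H_i=\sum_{l\in I\setminus\{i\}}c_l\,\rho(\cdot,x_l)^{-a}.
\]
Taking for $X$ the generators of isometries of $\Sp$, we find $dH_i(x_i)=0$. Taking a dilation centered at $x_i$, we find $H_i(x_i)=0$.
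\end{proof}

\begin{remark}\label{pent}
Balanced configurations do exist. Inscribe two regular pentagons in orthogonal great circles of the real sphere $S^3$, with charges $1$ on the first and $-1$ on the second. The differentials $dH_i(x_i)$ vanish by symmetry, and
\[
\pm H_i(x_i)=2(1-\cos\tfrac{2\pi}5)^{-a}+2(1-\cos\tfrac{4\pi}5)^{-a}-5 .
\]
This expression vanishes for some $a\in(2,3)$. It is the interaction term that appears for the test functions of \cite{CPW}.
\end{remark}

\subsection{Configurations of at most six points}\label{s32}

\begin{proposition}\label{six}
There is an absolute constant $a_0$ such that, for $a\ge a_0$, every balanced configuration with exponent $a$ has at least seven points.
\end{proposition}

We shall let $a\to\infty$ and obtain a packing of horoballs in equilibrium. Let $\mathfrak g$ be the Lie algebra of $\mathbf G$, with $\mathbb K=\C$. For non-proportional null vectors $Y,Y'$ and $A\in\mathfrak g$, put
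\[
\Omega_A(Y,Y')=\re\frac{[AY,Y']}{[Y,Y']}.
\]
This expression is antisymmetric, and it depends only on the two corresponding points of $\Sp$.

A \emph{stressed packing} consists of null vectors $Y_i$, signs $\epsilon_i$ and a nonzero real symmetric matrix $(w_{ij})$ with zero diagonal, with the following properties. The numbers $R_{ij}=|[Y_i,Y_j]|$ satisfy $R_{ij}\ge1$ for $i\ne j$. One has $\epsilon_i\epsilon_jw_{ij}\ge0$, and $w_{ij}=0$ unless $R_{ij}=1$. Finally,
\begin{equation}\label{equil}
\sum_{j\ne i}w_{ij}\,\Omega_A(Y_i,Y_j)=0\qquad\text{for all } i\text{ and all }A\in\mathfrak g .
\end{equation}

\begin{lemma}\label{pack}
A stressed packing has at least seven elements.
\end{lemma}

\begin{proof}
Suppose there are at most six. We say that $i$ and $j$ \emph{touch} if $R_{ij}=1$, and that they are \emph{neighbors} if $w_{ij}\ne0$. We discard the indices without neighbors.

\emph{The chart at $i$.} Choose coordinates $(\alpha,\beta,v)\in\C\times\C\times\C^n$ in which the form is $\alpha\bar\beta'+\beta\bar\alpha'-2v\cdot\bar v'$ and $Y_i=(1,0,0)$. For $j\ne i$ we can write $Y_j=\beta_j(\omega_j,1,z_j)$, with $|\beta_j|=R_{ij}$ and $\omega_j=|z_j|^2+\mathrm it_j$. Put $y_j=(z_j,t_j)$. The coordinates can be chosen so that any one prescribed $y_m$ is $0$. We have
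\[
R_{jl}=R_{ij}R_{il}\,|h(y_j,y_l)|,\qquad h(y,y')=\omega+\bar\omega'-2z\cdot\bar z' .
\]
The function
\[
y\mapsto|h(y,y')|^2=|z-z'|^4+(t-t'-2\operatorname{Im}z\cdot\bar z')^2
\]
is strictly convex. The vectors $AY_i$ fill the tangent space $\{(\alpha,\mathrm i\tau,v):\tau\in\R\}$ of the null cone, and for such a vector
\[
\Omega_A(Y_i,Y_j)=\re\alpha+\tau t_j-2\re v\cdot\bar z_j .
\]
So \eqref{equil} says that $\sum_jw_{ij}=0$ and $\sum_jw_{ij}y_j=0$. In other words, $i$ has neighbors of both signs, and there are positive probability weights $\mu_j$ on the neighbors of the same sign as $i$, and $\nu_j$ on those of the opposite sign, with
\begin{equation}\label{bary}
\sum\mu_jy_j=\sum\nu_jy_j .
\end{equation}
Expanding $|h|^2$ and using these relations, we find
\[
\sum_{j,l}w_{ij}w_{il}|h(y_j,y_l)|^2=2\Big(\sum_jw_{ij}|z_j|^2\Big)^2+4\Big\|\sum_jw_{ij}\,z_j\otimes\bar z_j\Big\|^2\ge0 .
\]
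Since $R_{jl}=|h(y_j,y_l)|$ for neighbors $j,l$ of $i$, this gives
\begin{equation}\label{L}
2\le2\sum\mu_j\nu_lR_{jl}^2\le\sum\mu_j\mu_lR_{jl}^2+\sum\nu_j\nu_lR_{jl}^2 .
\end{equation}
We draw two consequences.
\begin{enumerate}
\item[(A)] Every $i$ has two neighbors which have the same sign as each other and do not touch. Otherwise both sums on the right of \eqref{L} are less than $1$, because $R_{jj}=0$.
\item[(B)] Suppose $j$ is the only neighbor of $i$ with sign $\epsilon_j$. Then there is no $m\notin\{i,j\}$ such that $R_{lm}\le1$ for all the other neighbors $l$ of $i$. Indeed, \eqref{bary} and strict convexity would give $R_{jm}<1$.
\end{enumerate}
Each of the two sign classes has at least two elements, and its elements all have a neighbor in the same class.

\emph{Case 1: each class contains a pair that does not touch.} Then the classes are $\{1,2,3\}$ and $\{4,5,6\}$, say with $R_{13}>1$ and $R_{46}>1$. The only neighbor of $1$ in its own class is $2$, and $5$ touches both $4$ and $6$. This contradicts (B) with $i=1$, $j=2$, $m=5$.

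\emph{Case 2: all pairs in one class touch.} By (A), each element of the other class has two neighbors in its own class which do not touch. That class has at most four elements, so it is a cycle of neighbors $1,2,3,4$ with $R_{13}>1$ and $R_{24}>1$. The first class is then $\{5,6\}$.

By (B) with $i=1$ and $m=3$, both $5$ and $6$ are neighbors of $1$. The same holds for $2$, $3$ and $4$. Inequality \eqref{L} at $i=1$ gives $2\le\frac12R_{24}^2+\frac12$. So $R_{24}^2\ge3$, and likewise $R_{13}^2\ge3$.

In the chart at $1$ with $y_3=0$ we have $|\omega_2|=|\omega_4|=1/R_{13}$. Hence
\[
R_{24}\le|\omega_2|+|\omega_4|+2|z_2||z_4|\le4/R_{13}.
\]
We may assume that $R_{24}\le R_{13}$, and then
\[
R_{24}^2\le4,\qquad R_{13}^2\le\tfrac{16}3 .
\]

Now use the chart at $5$ with $y_6=0$. Here $|\omega_l|=1$ for $1\le l\le4$, and $\sum_{l=1}^4\nu_ly_l=0$. With $s=\nu_1+\nu_3>0$, inequality \eqref{L} gives
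\[
2\le2s(1-s)+\tfrac83s^2+2(1-s)^2=2-2s+\tfrac83s^2,
\]
so $s\ge\frac34$. We may assume that $\nu_4\le\nu_2$. Then
\begin{equation}\label{up}
\sum_l\nu_l|h(y_2,y_l)|^2\le s+4\nu_4\le2-s\le\tfrac54 .
\end{equation}
On the other hand, put $V=\sum\nu_l|z_l|^2$ and $x=(\sum\nu_l|2z_2\cdot\bar z_l|^2)^{1/2}$, so that $x^2\le4V|z_2|^2$. Since $\sum\nu_l(\bar\omega_l-2z_2\cdot\bar z_l)=V$, the left side of \eqref{up} equals
\[
1+2V|z_2|^2+\sum_l\nu_l|\bar\omega_l-2z_2\cdot\bar z_l|^2\ \ge\ 1+\tfrac12x^2+(1-x)^2\ \ge\ \tfrac43 .
\]
This contradicts \eqref{up}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{six}]
Given a balanced configuration, put
\[
Y_i=|c_i|^{-1/a}(x_i,1),\qquad\epsilon_i=\operatorname{sgn}c_i,\qquad w_{ij}=\epsilon_i\epsilon_jR_{ij}^{-a}\quad(i\neq j).
\]
At $Y=\lambda(\zeta,1)$, the function $\sum_{j\ne i}\epsilon_j|[Y,Y_j]|^{-a}$ equals $|\lambda|^{-a}H_i(\zeta)$. Differentiating along $e^{tA}Y_i$, we obtain \eqref{equil}. If $\mathbb K=\R$, then \eqref{equil} also holds for the complex group, because the imaginary part of the matrix $A$ does not contribute. Six points span at most six dimensions, and $n\ge5$ when $a$ is large. So we may assume that $\mathbb K^{n+1}=\C^6$.

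Suppose that balanced configurations with at most six points exist for a sequence $a\to\infty$. Multiply all the $Y_i$ by a common factor so that $\min_{i\ne j}R_{ij}=R_{12}=1$. Acting by $\mathbf G$ and changing phases, we may arrange that
\[
Y_{1}=2^{-1/2}(x,1),\qquad Y_2=2^{-1/2}(-x,1),\qquad Y_i=t_i(x_i,1),\quad t_i>0,
\]
for a fixed $x\in\Sp$. From $R_{1i}\ge1$ we get $t_i\ge2^{-1/2}$.

Along a subsequence, the number of points and the signs are constant, and
\[
x_i\to x_i^*,\qquad t_i\to t_i^*\in(0,\infty],\qquad w_{ij}\to w_{ij}^*\in[-1,1].
\]
Let $I=\{i:t_i^*<\infty\}$. The points $x_i^*$, $i\in I$, are distinct because $R_{ij}\ge1$.

Fix $i\in I$ and sum \eqref{equil} over all indices $l$ with $x_l^*=x_i^*$. The terms involving two such indices cancel by antisymmetry. In each remaining term the two limit points are distinct, so $\Omega_A$ converges, and $w_{lj}\to0$ unless $l,j\in I$. Hence \eqref{equil} holds for the limit vectors $Y_i^*$, $i\in I$, with the weights $w^*_{ij}$. Finally $|w_{12}^*|=1$, and $w_{ij}^*=0$ if $R_{ij}^*>1$. We have obtained a stressed packing with at most six elements, contrary to Lemma \ref{pack}.
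\end{proof}

\subsection{Hexagonal group actions}\label{s33}

\begin{proposition}\label{hex}
Let $\theta\in(0,\frac12)$. If $n$ is large enough and $0<\gamma\le\theta Q$, then \eqref{eq} has a sign-changing solution with $\E(u)<7$.
\end{proposition}

Write $\mathbb K^{n+1}=\C\times\mathbb K^{n'}$, where $n'=n$ if $\mathbb K=\C$ and $n'=n-1$ if $\mathbb K=\R$. Let $\Gamma$ be the product of $\mathbb Z_6$, which rotates the first factor, and the unitary or orthogonal group of the second factor. For $n\ge3$, every $\Gamma$-orbit in $\Sp$ has at least six points. Put
\[
m_\Gamma=\inf\{\E(u):u\in\mathcal N,\ u\text{ is }\Gamma\text{-invariant}\}.
\]

\begin{lemma}\label{min}
If $m_\Gamma<7$, then $m_\Gamma$ is attained by a sign-changing solution.
\end{lemma}

\begin{proof}
We first show that a minimizing sequence is an approximate solution. The argument is the usual deformation on the nodal Nehari set \cite{BWW}, here in dual variables. Let
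\[
\mathcal I(f)=\frac1{p'}\int|f|^{p'}-\frac12\int f\K f .
\]
For $u\in\mathcal N$ and $f=N(u)$ we have $\mathcal I(f)=(\frac1{p'}-\frac12)\E(u)$ and
\begin{equation}\label{quad}
\mathcal I(sf^+-tf^-)=\E(u^+)\ell(s)+\E(u^-)\ell(t)-\frac{(s-t)^2}2\int f^+\K f^-
\end{equation}
for $s,t>0$. Here $\ell(s)=s^{p'}/p'-s^2/2$ increases on $(0,1)$ and decreases on $(1,\infty)$.

Suppose that $u\in\mathcal N$ is invariant, $\E(u)\le7$ and $\|u-\K f\|_p\ge\eta>0$. Choose an invariant $\psi$ with $\|\psi\|_{p'}=1$ and $\mathcal I'(f)\psi\le-\eta$. On the square $|s-1|,|t-1|\le\tau$ consider
\[
F(s,t)=sf^+-tf^-+\tau\chi(s,t)\psi,
\]
where $0\le\chi\le1$ is continuous, vanishes on the boundary, and equals $1$ on the concentric square of half the size.

The derivative $\mathcal I'$ is uniformly continuous on bounded sets. So, by \eqref{double} and \eqref{quad}, there are $\tau,\eta'>0$, independent of $u$, such that $F^\pm\ne0$ and $\mathcal I(F)\le\mathcal I(f)-\eta'$ on the whole square. By \eqref{quad}, $\mathcal I'(F)F^+$ is positive for $s=1-\tau$ and negative for $s=1+\tau$. The same holds for $-\mathcal I'(F)F^-$ in the variable $t$. By the Poincar\'e--Miranda theorem, both vanish at some point, and there $N^{-1}(F)\in\mathcal N$. Thus $\E(u)\ge m_\Gamma+\eta'$, which proves the claim.

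Now let $(u_j)$ be minimizing and apply Lemma \ref{prof}. If there are no atoms in part (a), the convergence is strong, and the limit changes sign by \eqref{double}. Otherwise the atoms form a $\Gamma$-invariant set. Since $m_\Gamma<7$, they form a single orbit of six points, and $W=0$.

In that case all profiles concentrate. By \eqref{conc} there are exactly six of them, one at each atom. Each has energy less than $2$, so it has one sign by \eqref{double}. Hence one of $u_j^+,u_j^-$ tends to zero in $L^p$ near the first atom. By invariance it tends to zero near all the atoms, and so in $L^p(\Sp)$. This contradicts \eqref{double}.
\end{proof}

It remains to prove that $m_\Gamma<7$. Put
\[
\varphi_p(s)=\frac{|s|^p-s^2}{p-2}\quad(p>2),\qquad\varphi_2(s)=s^2\log|s| .
\]
For $c=(c_0,\dots,c_6)\in\R^7$ and $G\in(0,\infty)^7$, with $u=\sum c_lG_l$, define
\[
\Psi_p(c,G)=u^2+pu\sum_lc_l\frac{\varphi_p(G_l)}{G_l}-2\varphi_p(u).
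\]
This function is continuous in $(p,c,G)$ for $p\ge2$, and homogeneous of degree $p$ in $G$. For $p>2$ it equals
\[
\frac1{p-2}\Big(pu\sum_l c_lG_l^{p-1}-2|u|^p\Big).
\]
It also satisfies
\begin{equation}\label{ray}
\Psi_p(\tau c,G)=\tau^2\Psi_p(c,G)-2\varphi_p(\tau)|u|^p,\qquad\varphi_p(\tau)\ge\tau^2\log\tau\qquad(\tau>0).
\end{equation}
Let $e_0=0$ and $e_l=e^{\mathrm il\pi/3}\in\C=\R^2$ for $1\le l\le6$, and let $\mathcal C=\{(s,-t,\dots,-t):s,t\ge0\}\subset\R^7$. The following lemma treats the limit $n\to\infty$.

\begin{lemma}\label{gauss}
Fix $p\ge2$. For $L>0$ define $G_l>0$ on $\R^2$ by $G_l^p=(2\pi)^{-1}e^{-|x-\sqrt{2L}e_l|^2/2}$, and put $\mathcal J(c)=\int_{\R^2}\Psi_p(c,G)\,dx$. If $L$ is large, then $\sup_{\mathcal C}\mathcal J<7$.
\end{lemma}

\begin{proof}
Write $\varphi=\varphi_p$. For $\alpha_l\ge0$ with $\sum\alpha_l=p$, completing the square gives
\begin{equation}\label{gint}
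\int\prod_lG_l^{\alpha_l}\,dx=\exp\Big(-\frac L{p^2}\sum_{i<l}\alpha_i\alpha_l|e_i-e_l|^2\Big).
\end{equation}
Let $c$ range in a bounded set. Let $\Psi_i$ be the value of $\Psi_p$ when only $c_i$ is kept and the other coefficients are set to zero. Let $\Psi_i+\Psi_l+\Psi_{il}$ be its value when only $c_i$ and $c_l$ are kept. Write
\[
\Psi_p=\sum_i\Psi_i+\sum_{i<l}\Psi_{il}+\mathcal R .
\]
All these terms are homogeneous of degree $p$ in $G$.

\emph{Single terms.} We have $\int\Psi_i=c_i^2-2\varphi(c_i)$. This function has maximum $1$, attained only at $c_i=\pm1$, where its second derivative is $-2p$.

\emph{Pair terms.} When $G_i=1\ge G_l=y$,
\[
\Psi_{il}=c_ic_l\Big(2y+p\frac{\varphi(y)}y\Big)-2\big(\varphi(c_i+c_ly)-\varphi(c_i)-\varphi(c_ly)\big).
\]
The derivative $\varphi'$ is locally H\"older continuous of every order less than $1$. So $\Psi_{il}$ and its gradient in $c$ are $O(y^{1-\delta})$ for every $\delta>0$. Fix $\lambda$ slightly smaller than $(p-1)/p^2$. By homogeneity and \eqref{gint}, $\int\Psi_{il}$ and its gradient in $c$ are $O(e^{-\lambda L|e_i-e_l|^2})$.

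\emph{The remainder.} Terms quadratic in $c$ do not contribute to $\mathcal R$. Order the $G_l$ decreasingly as $G_{(1)}\ge G_{(2)}\ge\cdots$, and normalize $G_{(1)}=1$. By telescoping, $\mathcal R$ is a linear combination of finitely many differences
\[
\varphi(x+h+h')-\varphi(x+h)-\varphi(x+h')+\varphi(x),\qquad |x|\le C,\quad|h|\le CG_{(2)},\quad|h'|\le CG_{(3)} .
\]
These are $O(G_{(2)}G_{(3)})$ if $p>2$, and $O(G_{(2)}^{1/3}G_{(3)})$ if $p=2$. In both cases, with $\beta=\min\{1,p/3\}$,
\[
|\mathcal R|\le C\sum_{i,l,m\text{ distinct}}G_i^{p-2\beta}G_l^\beta G_m^\beta .
\]
By \eqref{gint}, $\int|\mathcal R|=O(e^{-\lambda'L})$, where $\lambda'=1/3$ for $p\le3$ and $\lambda'=(2p-3)/p^2$ for $p\ge3$.

\emph{Optimizing the coefficients.} For $|c|=1$ and large $L$, $\mathcal J(c)$ is bounded above and $\int|u|^p$ is bounded away from zero. So \eqref{ray} confines the maximization to a bounded set independent of $L$. Let $c^*=(1,-1,\dots,-1)$. On that part of $\mathcal C$, the single terms add up to at most $7-C^{-1}|c-c^*|^2$, and the pair terms have Lipschitz constant $O(e^{-\lambda L})$. Therefore
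\[
\sup_{\mathcal C}\mathcal J\le7+\sum_{i<l}\int\Psi_{il}(c^*)+O(e^{-2\lambda L})+O(e^{-\lambda'L}).
\]

\emph{The cancellation.} Twelve pairs have $|e_i-e_l|=1$. In six of them the signs in $c^*$ agree, and in six they are opposite. All other pairs have $|e_i-e_l|^2\ge3$. The terms containing the factor $c_ic_l$ cancel between the two groups of six, and we obtain
\[
\sum_{i<l}\int\Psi_{il}(c^*)=-12\int D\,dx+O(e^{-3\lambda L}),
\]
where
\[
D=\varphi(G_0+G_1)+\varphi(G_0-G_1)-2\varphi(G_0)-2\varphi(G_1).
\]
We have $\varphi(s)\ge s^2-s$ for $s\ge0$, and $\varphi\le0$ on $[0,1]$. Hence, for $0\le y\le1$,
\[
\varphi(1+y)+\varphi(1-y)-2\varphi(y)\ge2y^2 .
\]
By homogeneity and symmetry, $\int D\ge4\int_{\{G_1\le G_0\}}G_0^{p-2}G_1^2$.

If $p\le4$, the last integral is at least $\int_{\{G_1\le G_0\}}G_1^p\ge C^{-1}L^{-1/2}e^{-L/4}$. If $p\ge4$, its integrand is $e^{-(2p-4)L/p^2}$ times a Gaussian probability density centered in the half-plane $\{G_1\le G_0\}$. In both cases
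\[
\int D\ge C^{-1}L^{-1/2}e^{-\lambda''L},\qquad
\lambda''=\begin{cases}1/4,&2\le p\le4,\\(2p-4)/p^2,&p\ge4 .\end{cases}
\]
Finally, $\lambda''<\lambda'$ and $\lambda''<2(p-1)/p^2$ for all $p\ge2$. So we may assume $\lambda''<2\lambda$, and the negative term dominates all the errors when $L$ is large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{hex}]
By Lemma \ref{min} it suffices to show that $m_\Gamma<7$. Suppose that this fails along a sequence with $n\to\infty$ and $\gamma\le\theta Q$. We may assume that $p\to p_0\in[2,\frac2{1-2\theta}]$. Fix $L$ as in Lemma \ref{gauss} for $p_0$, and put
\[
U_l=U_{b_l},\qquad b_l=\sqrt{2L/Q}\,(e_l,0),\qquad\mathcal J_n(c)=\int_\Sp\Psi_p\big(c,(U_l)_l\big)\,d\sigma .
\]
Note that $U_0=1$.

Let $\zeta_1\in\C$ be the first component of $\zeta\in\Sp$, and put $x=\sqrt Q\,\zeta_1\in\R^2$. As $n\to\infty$, the law of $x$ tends to the standard Gaussian measure, with uniformly sub-Gaussian tails. For $l\ge1$ we have $|\log U_l|\le C(1+|x|)$ and, locally uniformly in $x$,
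\[
p\log U_l\to\sqrt{2L}\,\langle x,e_l\rangle-L=p_0\log(G_l/G_0).
\]
By homogeneity, $\mathcal J_n\to\mathcal J$ locally uniformly in $c$. Likewise $\int|\sum c_lU_l|^p\,d\sigma\to\int|\sum c_lG_l|^{p_0}dx$, and the limit is positive for $c\ne0$. In particular the $U_l$ are linearly independent for large $n$. Using \eqref{ray} for large $|c|$, we conclude that $\sup_{\mathcal C}\mathcal J_n<7$ for large $n$.

Now let $u_t=(1-t)U_0-t\sum_{l=1}^6U_l$ and $f_t=N(u_t)$ for $0\le t\le1$. These functions are continuous, nonzero and $\Gamma$-invariant. They change sign exactly for $t$ in a nonempty interval $(t_0,t_1)$. On this interval put
\[
\Lambda_\pm(t)=\pm\,\E(u_t^\pm)^{-1}\int f_t^\pm\K f_t .
\]
Near $t_0$ we have $\K f_t>0$ everywhere, so $\Lambda_+>0>\Lambda_-$. Near $t_1$ the signs are reversed. Hence $\Lambda_+=\Lambda_-$ for some $t$, and the common value $\E(u_t)^{-1}\int f_t\K f_t$ is positive. A positive multiple $u=\sum c_lU_l$ of this $u_t$ then belongs to $\mathcal N$, and $c\in\mathcal C$.

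Put $f=N(u)$ and $F=\sum c_lU_l^{p-1}$, so that $\K F=u$. Since $\int f\K f=\int fu=\E(u)$,
\[
0\le\int(f-F)\K(f-F)=\int uF-\E(u).
\]
Therefore
\[
m_\Gamma\le\E(u)\le\frac{p\int uF-2\E(u)}{p-2}=\mathcal J_n(c)<7,
\]
a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{s34}
We begin with an observation. Let $(u_j)$ be a bounded sequence of sign-changing solutions, and suppose that none of its $k$ profiles changes sign. Then $k\ge2$, since otherwise one of $u_j^+,u_j^-$ would tend to zero in $L^p$, contrary to \eqref{double}. By Proposition \ref{blow}, there is a balanced configuration with at most $k$ points, and $k\le\lim\E(u_j)$.

(i) By \eqref{double}, every sign-changing solution has $\E>2$. Suppose that $\E(u_j)\to2$ along such solutions. Each profile has energy at most $2$, so none changes sign. We obtain a balanced configuration with two points, which is impossible. Hence $\E_*>2$.

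(ii) Choose $n_\theta$ so that, for $n\ge n_\theta$, Proposition \ref{hex} applies and $(\frac12-\theta)Q\ge a_0$. Then $a\ge a_0$ and $\E_*<7$.

Let $M<\min\{7,\E_*+1\}$, and let $(u_j)$ be sign-changing solutions with $\E(u_j)\le M$. If no profile changed sign, there would be a balanced configuration with at most six points, contrary to Proposition \ref{six}. So some profile $W_1$ changes sign, and $\E(W_1)\ge\E_*$. Since $M<\E_*+1$, there is no other profile. Thus, along a subsequence,
\[
T_{g_{1j}}^{-1}u_j\to W_1\quad\text{in }L^p .
\]
This is the asserted compactness. Applied to a minimizing sequence, it gives a sign-changing solution with $\E(W_1)=\E_*$. \hfill$\square$

\begin{remark}
The threshold $n_\theta$ is not explicit, because Propositions \ref{six} and \ref{hex} are proved by passing to a limit. We do not prove that $\E_*$ is attained in small dimensions, and we do not identify the minimizer. For every $n$ and $\gamma$ for which nodal solutions exist, the observation in \S\ref{s34} shows that $\E_*$ is attained unless there is a balanced configuration with exponent $a$ and at most $\E_*$ points.
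\end{remark}

The following table places Theorem \ref{main} beside the earlier energy bounds.

\begin{center}\small
\begin{tabular}{|c|c|c|c|}
\hline
Problem & Range & Conclusion & Source\\ \hline
$(\mathbf{FYE})_1$ & $n\ge3$ & $\E_*>2$ & \cite{Weth}\\ \hline
$(\mathbf{FYE})_1$ & $n\ge7$ & $\E_*<10$ & \cite{CPW}\\ \hline
$(\mathbf{FYH})_\gamma$, $(\mathbf{FYE})_\gamma$ & all $n$ and $\gamma$ & $\E_*>2$ & Theorem \ref{main}(i)\\ \hline
$(\mathbf{FYH})_\gamma$, $(\mathbf{FYE})_\gamma$ & $n\ge n_\theta$, $\gamma\le\theta Q$ & $\E_*<7$, $\E_*$ attained & Theorem \ref{main}(ii)\\ \hline
\end{tabular}
\end{center}

\end{document}
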